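# Recognizing k-Leaf Powers: Linear Time for Every k, and the Optimal Dependence on k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that recognizing k-leaf powers is fixed-parameter tractable in k, answering a question of Lafond and of Dupré la Tour, Lafond and Ndiaye. A k-leaf root can be found in time $2^{O(k^2)}n^2$, and also in linear time for every fixed k. Under the Exponential Time Hypothesis, the dependence $2^{O(k^2)}$ is optimal. The best previous bound was $n^{g(k)}$, where g is a tower of exponentials.

## 1. Introduction

A *k-leaf root* of a graph G is a tree with leaf set V(G) in which two distinct leaves are at distance at most k exactly when they are adjacent in G [NRT02]. A graph with such a root is a *k-leaf power*. The least possible k is its *leaf rank*, and a root attaining it is *optimal*. Throughout, G has n vertices and m edges.

**Previous results.**

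- Linear-time recognition was known for k ≤ 5 [BL06, BLS08, CK07]. Ducoffe [D19] gave a polynomial algorithm for k = 6.
- Eppstein and Havvaei [EH20] proved fixed-parameter tractability in k plus the degeneracy of G.
- For general graphs and general k, the best algorithm was Lafond's [L23]. It takes time $n^{g(k)}$, where g(k) is a tower whose height grows with k.
- Dupré la Tour, Lafond and Ndiaye [DLN26] proved NP-completeness when k is part of the input. They asked whether the problem is fixed-parameter tractable and whether the tower can be avoided.
- Optimal leaf roots can be computed in linear time for chordal cographs [LR24]. Ceban and Rosenke [CR26] extended this to chordal graphs excluding two of the bull, dart and gem.

**New results.**

**Theorem 1.** Given G and k ≥ 2, one can deterministically construct a k-leaf root of G, or decide that none exists, within either of the following time bounds:

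- (a) $2^{O(k^2)}\,n^2$;
- (b) $2^{O(k^3\log k)}\,(n+m)$.

**Theorem 2.** Unless the Exponential Time Hypothesis (ETH) fails, k-leaf powers cannot be recognized in time $2^{o(k^2)}n^{O(1)}$.

Trying k = 2, 3, … gives an optimal leaf root of *every* leaf power within the bounds of Theorem 1, with k replaced by the leaf rank. This complements [LR24, CR26], which allow unbounded leaf rank but restrict the graph. Theorem 1 also holds for k-Steiner powers (Section 7).

**Method.** Choose a root that maximizes the sum of all pairwise distances. We show that, for every sufficiently simple cut of G, the two sides overlap in only a small part of this root. Otherwise they could be pulled apart. Dynamic programming along any hierarchy of such cuts therefore finds a root.

The strategy of bounding the interaction between an unknown solution and a known decomposition comes from treewidth algorithms [BK96, BP22]. For (a) we obtain the hierarchy by iterative compression [RSV04]. For (b) we obtain it from an auxiliary graph of treewidth O(k).

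We work on the word RAM. Lazily initialized arrays give constant-time adjacency and membership queries.

## 2. Models and their cores

The cases k = 2 and n ≤ 2 are trivial. Put θ = k − 2 ≥ 1.

A *model* of G = (V,E) is a tree T with a placement of the vertices of G at nodes of T, not necessarily injective, such that distinct u, v are adjacent exactly when d(u,v) ≤ θ. Here d is the distance in T, and we identify vertices with their positions.

Moving each leaf of a k-leaf root to its neighbor gives a model. Conversely, prune a model to the subtree spanned by V and attach one new leaf for each vertex. This gives a k-leaf root. Models of different components can be joined by paths of length θ + 1. So in Sections 2–5 we assume that G is connected, and we look for a model.

We regard T as a metric space with edges of length one. A *site* is a node or the midpoint of an edge. We use the four-point inequality

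$$d(a,b)+d(c,e)\le\max\{d(a,c)+d(b,e),\ d(a,e)+d(b,c)\}.$$

For nonempty X ⊆ V, the *center* c(X) is the midpoint of a longest path between members of X, and r(X) is half its length. The center is a site. For every point p,

$$\max_{u\in X}d(p,u)=d(p,c(X))+r(X).\tag{1}$$

Taking p = c(Y) gives

$$X\subseteq Y\ \Longrightarrow\ d(c(X),c(Y))\le r(Y)-r(X).\tag{2}$$

A *side* of an edge e of T is a component of T − e. Fix a partition of V into at least two nonempty parts. A side is *private* if the vertices placed in it form a proper, possibly empty, subset of one part. The *core* of the partition is what remains of T after all private sides are deleted. Write C(A) for the core of {A, V∖A}.

**Lemma 3.**

1. A core is a nonempty subtree. An edge belongs to it exactly when neither of its sides is private. Every component of its complement is a private side. In particular, every path between vertices of different parts meets the core.
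2. With at most θ exceptions, each edge of C(A) has vertices of both A and V∖A on each side.
3. The core Q of a three-part partition {A₁,A₂,A₃} is C(A₁) ∪ C(A₂) ∪ C(A₃). For u ∈ Aᵢ, the node of Q nearest to u is the node of C(Aᵢ) nearest to u.

*Proof.* (1) Two proper subsets of parts cannot cover V. Hence the complements of the private sides are pairwise intersecting subtrees, and their intersection is a nonempty subtree by the Helly property. The other statements follow because a side contained in a private side is private.

(2) An exceptional edge has exactly A on one side and V∖A on the other. Some edge uv of G leaves A. All exceptional edges lie on the u–v path, which has length at most θ.

(3) A side that is private for the three-part partition is private for each {Aᵢ, V∖Aᵢ}. So C(Aᵢ) ⊆ Q.

Conversely, let e be an edge of Q. If some Aᵢ meets both sides of e, then both sides also meet V∖Aᵢ, so e is in C(Aᵢ). Otherwise e separates one part Aᵢ from the other two, and again e is in C(Aᵢ).

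Finally, suppose u ∈ Aᵢ lies outside C(Aᵢ). The vertices in its component of T − C(Aᵢ) form a proper subset of Aᵢ. That component is therefore disjoint from Q. ∎

Call a model *taut* if it maximizes $\sum_{u,v}d(u,v)$ among all models of G. As G is connected, this sum is a bounded integer. So a taut model exists whenever a model does.

The *hull* of a set of points of T is the smallest connected subset containing it.

**Lemma 4 (unfolding).** Fix a taut model and a set A with ∅ ≠ A ≠ V. Let 𝒳 be a family of nonempty vertex sets such that, for every edge uv of G with u ∈ A and v ∉ A, some X ∈ 𝒳 satisfies u ∈ X ⊆ N[v]. If the hull of {c(X) : X ∈ 𝒳} has total length λ, then C(A) has at most 2λ + 1 + θ edges.

*Proof.* Extend the hull to the smallest subtree R made of nodes and whole edges. As centers are sites, R has at most 2λ + 1 edges.

Take two copies of T and identify them along R. Place A in the first copy and V∖A in the second. Distances within A and within V∖A are unchanged. For u ∈ A and v ∉ A, the new distance is

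$$\min_{p\in R}\bigl(d(u,p)+d(p,v)\bigr)\ \ge\ d(u,v),$$

with equality exactly when the old u–v path meets R. Thus non-edges are preserved.

If uv is an edge, choose X as in the hypothesis. By (1),

$$d(u,c(X))+d(c(X),v)\le r(X)+d(c(X),v)=\max_{w\in X}d(w,v)\le\theta.$$

So the new tree is a model. By tautness no distance has increased. Hence every path of T from A to V∖A meets R.

An edge outside R has a side disjoint from R, and that side cannot meet both A and V∖A. Now apply Lemma 3(2). ∎

The taut model does not depend on A, so the lemma bounds the cores of all cuts simultaneously.

## 3. The dynamic program

A *hierarchy* is a rooted binary tree of subsets of V. Its root is V, its leaves are the singletons, and every non-leaf is the disjoint union of its two children.

The *type* of u in A is $\tau_A(u)=N(u)\setminus A$. If A has children A₁ and A₂, then the type of u in Aᵢ determines its type in A. Also, the types of u ∈ A₁ and v ∈ A₂ determine whether uv is an edge, so we may speak of adjacent types. The *type tables* record these two relations and the inclusion order on the types of each set. Types are stored by name.

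A *profile* of A is a set of pairs (i,τ), with i ∈ {0,…,θ+1} and τ a type of A, such that any two members (i,τ), (i′,τ′) with i ≤ i′ satisfy τ ⊇ τ′. In particular, each i occurs at most once.

**Proposition 5.** Suppose we are given ρ ≥ θ and a hierarchy with its type tables, in which every set has at most M profiles. There is an algorithm with running time $(\rho M)^{O(\rho)}n$ that either fails or outputs a model with O(ρn) nodes. It succeeds if G has a model in which C(A) has at most ρ edges for every A ≠ V in the hierarchy.

*Proof.* For a subtree R, let $\pi_R$ denote the nearest-node projection onto R. Given a model of G[A] and a subtree R of it, its *sketch* on R is the pair (R,S), where

$$S=\{(\pi_R(u),\ \min\{d(u,R),\theta+1\},\ \tau_A(u)) : u\in A\}.$$

A sketch is *admissible* if R has at most ρ edges and, for each node x of R, the set {(i,τ) : (x,i,τ) ∈ S} is a profile. Up to renaming nodes, there are $(\rho M)^{O(\rho)}$ admissible sketches. We compute a table of admissible sketches for each A, from the leaves upward.

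For A = {u}, store every admissible pair $(R,\{(x,0,\tau_A(u))\})$.

Let A have children A₁, A₂. Enumerate

- stored sketches (R₁,S₁) and (R₂,S₂) of the children;
- a tree Q with at most 3ρ edges, with embeddings of R₁ and R₂ as subtrees;
- a subtree R of Q.

For all (x,i,τ) ∈ S₁ and (y,j,σ) ∈ S₂, test that

$$i+d_Q(x,y)+j\le\theta\iff\tau\text{ and }\sigma\text{ are adjacent}.\tag{3}$$

If all tests pass, replace each (x,i,τ) ∈ S₁ ∪ S₂ by

$$(\pi_R(x),\ \min\{i+d_Q(x,R),\theta+1\},\ \tau\setminus A).$$

Store the resulting pair (R,S) if it is admissible. The algorithm succeeds if the table of V is nonempty.

*Soundness.* We claim that every stored pair is the sketch of a model of G[A]. This is clear for singletons. In the inductive step, glue the two child models to Q along R₁ and R₂, keeping them otherwise disjoint. The result is a tree in which distances within each child are unchanged. For u ∈ A₁ and v ∈ A₂,

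$$d(u,v)=d(u,R_1)+d_Q(\pi_{R_1}(u),\pi_{R_2}(v))+d(v,R_2).\tag{4}$$

Truncation at θ + 1 does not affect comparison with θ. So (3) says that the glued tree is a model of G[A], and (R,S) is its sketch. Tracing back from V glues O(n) trees of size O(ρ).

*Completeness.* Fix a model as in the statement. We show that, for every A ≠ V, the table of A contains the sketch of its restriction to A on C(A).

This sketch is admissible. Indeed, every path from u ∈ A to V∖A passes through the projection of u onto C(A). Of two vertices with the same projection, the nearer one therefore has every outside neighbor of the farther one. Vertices at distance more than θ from C(A) have empty type. In particular, the claim holds for singletons.

For the inductive step, let Q be the core of {A₁, A₂, V∖A}, and take Rᵢ = C(Aᵢ) and R = C(A). By Lemma 3, Q contains these three trees and has at most 3ρ edges. Moreover, each u ∈ Aᵢ has the same projection onto Q as onto Rᵢ, and every A₁–A₂ path meets Q. Hence (4) holds, the tests pass, and the computed sketch is the required one.

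For A = V, use Q = C(A₁) = C(A₂) and let R be any node of Q. All types of V are empty, so the result is admissible. ∎

Both algorithms use the following two routines.

**Building a hierarchy.** Let U be a rooted tree, and let ψ map V to its nodes. Process U from the leaves upward. At a node x, merge one at a time the nonempty sets delivered by its children and the singletons {v} with ψ(v) = x. Every set A created at x, including these singletons, has the following property:

$$\text{every path of }U\text{ from }\psi(A)\text{ to }\psi(V\setminus A)\text{ contains }x.\tag{5}$$

**Computing the type tables.** Suppose that, for each set A, we can compute a *label* of any given u ∈ A in time $\theta^{O(1)}$. Suppose also that equal labels imply equal types, and that each set has $\theta^{O(1)}$ labels. Then the type tables can be computed in time $\theta^{O(1)}n$, as follows.

Going upward, keep one representative of each label among the representatives of the two children. Every type remains represented, and adjacency of types is read off the representatives.

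Going downward, compute inclusions, and hence equalities, of types. We have $\tau_{A_1}(u)\supseteq\tau_{A_1}(u')$ exactly when $\tau_A(u)\supseteq\tau_A(u')$ and every representative of A₂ adjacent to u′ is adjacent to u.

## 4. Proof of Theorem 1(a)

Leaf powers are chordal, so reject G if it is not. Otherwise add the vertices in the reverse of a perfect elimination ordering [RTL76]. Every intermediate graph is connected, and its newest vertex is simplicial. If an intermediate graph has no model, neither does G.

It therefore suffices to solve the following problem in time $2^{O(\theta^2)}n$: given a simplicial vertex v and a model T′ of G − v with O(θn) nodes, find a model of G with O(θn) nodes if G has a model.

Choose a neighbor z of v, and root T′ at the position of z. Build the hierarchy of V∖{v} from T′, merging {z} last. Then merge {v}. Write d′ for distance in T′.

*Profiles.* Let A be created at the node x. By (5), for u ∈ A and w ∉ A ∪ {v},

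$$uw\in E\iff d'(u,x)+d'(x,w)\le\theta.\tag{6}$$

So we may label u by min{d′(u,x), θ+1}, together with one bit recording adjacency to v.

By (6), the sets τ∖{v}, for τ a type of A, form a chain with at most θ + 2 members. A profile is specified by its set of first coordinates, a monotone sequence in this chain, and one bit per coordinate. Hence $M=2^{O(\theta)}$. The sets {v} and V have only one type.

*Cores.* Suppose G has a model, and fix a taut one. Centers, radii and cores now refer to this model.

If A or V∖A is a singleton, then C(A) has at most θ edges by Lemma 3(2). Every other set A ≠ V of the hierarchy avoids both v and z. For such a set, let 𝒳 consist of the nonempty sets N(w) ∩ A with w ∉ A. This family satisfies the hypothesis of Lemma 4. By (1), all its members have radius at most θ.

By (6), the members with w ≠ v form a chain. Summing (2) along the chain shows that a walk of length at most θ visits all their centers.

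Since v is simplicial, N(v) ∩ A ⊆ N(z) ∩ A. By (2), the one remaining center, if there is one, lies within θ of this walk. Thus λ ≤ 2θ.

Proposition 5 now applies with ρ = 5θ + 1. It takes time $2^{O(\theta^2)}n$, and its bound on the output size does not depend on T′. There are n rounds, which proves (a). ∎

## 5. Proof of Theorem 1(b)

For linear time we must find a hierarchy without knowing a model. We use an analogue, for closed neighborhoods, of the clique arrangement of [NRT02, NR16]. The height bound below parallels the one for clique intersections in [D19].

For nonempty U ⊆ V, put $U^*=\bigcap_{u\in U}N[u]$. Let 𝓛 be the family of all nonempty sets of this form, ordered by inclusion. For Z ∈ 𝓛 we have $Z^*\in\mathcal L$ and $Z^{**}=Z$. The smallest member of 𝓛 containing v is $Z_v=N[v]^*$.

Define a graph H on 𝓛. Its edges are the cover pairs of the inclusion order, together with the pairs $\{Z_v,N[v]\}$ for which $Z_v\ne N[v]$.

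### 5.1 The structure of H

Suppose G has a model T. A *ball* is a pair (x,j), where x is a site and j ∈ {0, ½, …, θ}, such that the set B(x,j) of vertices within distance j of x is nonempty. Write (x,j) ≤ (x′,j′) if d(x,x′) ≤ j′ − j. The map $W(x,j)=B(x,j)^*$ reverses this order.

Let β(x) be the family of nonempty sets W(x,j) at the site x. It is a chain of at most 2θ + 1 members of 𝓛. Let $T_Z$ be the set of sites x with Z ∈ β(x). We regard the sites as the nodes of the tree obtained by subdividing every edge of T once.

Every vertex of W(x,j) is within 2θ of x. By (1),

$$Y\in\mathcal L\text{ is contained in a member of }\beta(x)\ \Longrightarrow\ d(x,c(Y))\le2\theta.\tag{7}$$

**Lemma 6.** Each $T_Z$ is nonempty and connected. For each edge ZZ′ of H, the set $T_Z\cup T_{Z'}$ is connected. The treewidth of H is at most 4θ + 1, and chains in 𝓛 have at most 2θ + 1 members.

*Proof.* When U and $U^*$ are nonempty, put b(U) = (c(U), r(U)). By (1), this is a ball, $W(b(U))=U^*$, and b(U) ≤ (x,j) exactly when U ⊆ B(x,j). In particular, $Z=W(b(Z^*))$, so $T_Z$ is nonempty.

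We use the following observation. If (x,j) ≤ (x′,j′), then every site p between x and x′ carries an intermediate ball, namely (p, j + d(x,p)).

Suppose Z = W(x,j), and put U = B(x,j). Then b(U) is below both (x,j) and $b(Z^*)$, and W equals Z on all three balls. It therefore equals Z on all intermediate balls. This connects x to $c(Z^*)$ within $T_Z$.

If Z ⊂ Z′ is a cover pair, then $b(Z'^*)\le b(Z^*)$. On every intermediate ball, W equals Z or Z′. So $T_Z\cup T_{Z'}$ is connected. For the other edges of H, both N[v] = W(v,0) and $Z_v=W(v,\theta)$ belong to β(v).

Root the subdivided tree. The bags β(x) ∪ β(parent of x) then form a tree decomposition of H of width at most 4θ + 1.

Finally, along a chain in 𝓛 the balls $b(Z^*)$ are distinct and comparable. They therefore have distinct radii. ∎

A *join tree* of a set family is a tree on its members in which the members containing any given element form a subtree.

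**Lemma 7.** If G has a model, then every subfamily of 𝓛 has a join tree.

*Proof.* This is a standard property of balls in trees. For each member Zᵢ, attach a new segment of length $r(Z_i^*)$ at $c(Z_i^*)$, and call its far end pᵢ. By (1), Zᵢ consists of the vertices within θ of pᵢ.

Fix a point o. Choose pᵢ farthest from o, and then pⱼ nearest to pᵢ with j ≠ i. For l ≠ i, the four-point inequality gives

$$d(p_j,p_l)+d(o,p_i)\le d(o,p_i)+d(p_i,p_l).$$

So $d(p_j,p_l)\le d(p_i,p_l)$. For $w\in Z_i\cap Z_l$, the four-point inequality now gives

$$d(w,p_j)+d(p_i,p_l)\le\theta+d(p_i,p_l).$$

Hence $Z_i\cap Z_l\subseteq Z_j$ for all l ≠ i. By induction, take a join tree of the other members, and attach Zᵢ to Zⱼ. ∎

From now on, the algorithm rejects whenever it finds that a property proved for graphs with a model fails.

**Lemma 8.** In time $2^{O(\theta)}(n+m)$ one can list the members of 𝓛 and compute H, or correctly reject G.

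*Proof.* We repeatedly remove the maximal members of 𝓛. We maintain a family F, without repetitions, whose nonempty intersections are exactly the members not yet removed. Initially F consists of the closed neighborhoods.

Write ‖F‖ for the sum of the sizes of the members of F. A join tree of F can be found, or shown not to exist, in time O(‖F‖) [TY84]. A member is non-maximal exactly when it is contained in a neighbor in this tree. The intersections along the tree edges have total size at most ‖F‖, by charging each to the child. They can be computed in time O(‖F‖).

Let Y be maximal, and let X be a lower cover of Y in 𝓛. Some Y′ ∈ F other than Y contains X. If Y″ is the neighbor of Y toward Y′, then X ⊆ Y ∩ Y″ ⊊ Y, so X = Y ∩ Y″. Thus the lower covers of Y are exactly the maximal sets among its nonempty intersections with its neighbors. We find them using a join tree of this smaller family.

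Replace every maximal Y by its lower covers. This preserves the invariant, because every member of 𝓛 properly contained in Y lies in one of them. Repetitions are removed by radix sorting.

Each round takes time O(‖F‖ + n) and at most doubles ‖F‖. By Lemma 6, there are at most 2θ + 1 rounds. A final scan of the listed sets finds each $Z_v$. ∎

### 5.2 A hierarchy with small cores

Korhonen's algorithm [K21] takes time $2^{O(w)}$ times the number of nodes, and either finds a tree decomposition of width at most 2w + 1 or reports treewidth greater than w. Apply it to H with w = 4θ + 1. Making every bag a clique gives a triangulation H⁺ of H, that is, a chordal supergraph, with clique number O(θ).

We use two standard facts.

- Deleting an edge from a chordal graph preserves chordality exactly when the edge lies in only one maximal clique. A triangulation is inclusion-minimal if no added edge can be deleted in this way [RTL76].
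- Let K be a maximal clique of a minimal triangulation of H, and let Z, Z′ ∈ K be non-adjacent in H. Then some minimal separator S ⊆ K of H contains both [BT01]. In particular, two components of H − S each contain a neighbor of Z and a neighbor of Z′.

We make H⁺ minimal in time $2^{O(\theta)}|\mathcal L|$. List all its cliques, with pointers to their subsets. For each clique, count its one-element extensions. For each edge, list the maximal cliques containing it. Deleting an edge whose only maximal clique is K changes these records only for subsets of K. So each of the O(θ|𝓛|) deletions costs $2^{O(\theta)}$.

The next lemma is related to the bounds on diameters of minimal separators in [CDN16].

**Lemma 9.** Let K be a maximal clique of the minimal triangulation H⁺. In every model of G, the hull of {c(Z) : Z ∈ K} has length O(θ²).

*Proof.* We claim that every site x of the hull is within 2θ of one of these centers. Suppose not, and choose Z, Z′ ∈ K with x between c(Z) and c(Z′).

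By (7), x separates $T_Z$ from $T_{Z'}$. By Lemma 6, Z and Z′ are non-adjacent in H, and every Z–Z′ path of H has an internal node in β(x). Take S ⊆ K as in the second fact above. Then two different components of H − S meet β(x).

But any two members of β(x) are comparable, so they are joined by a path of cover pairs lying below the larger one. By (7) and the choice of x, this path avoids K. This contradiction proves the claim.

Cutting the hull at the centers and at its branch points leaves fewer than 2|K| segments. By the claim, each has length at most 4θ + 1. ∎

Root a clique tree of H⁺, and map each vertex v to a maximal clique containing both $Z_v$ and N[v]. Build the corresponding hierarchy. If A is created at K, then for u ∈ A and v ∉ A,

$$uv\in E\iff u\in Z\subseteq N[v]\text{ for some }Z\in K.\tag{8}$$

Indeed, if uv is an edge, then a path of cover pairs leads from $Z_u$ up to N[v]. By (5) and the separation property of tree decompositions, this path meets K. The converse is immediate.

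By (8), we may label u by {Z ∈ K : u ∈ Z}. Suppose G has a model. No three members of 𝓛 can have, for each pair of them, a vertex in exactly that pair, since they would have no join tree. So the labels shatter no three elements of K. By the Sauer–Shelah lemma there are O(θ²) labels. Hence $M=2^{O(\theta\log\theta)}$.

By (8) again, Lemma 4 applies with 𝒳 = K. Lemma 9 then shows that, in a taut model, all cores C(A) of the hierarchy have O(θ²) edges.

Proposition 5 therefore finds a model, if one exists, in time $2^{O(\theta^3\log\theta)}n$. Together with Lemma 8, this proves (b). ∎

## 6. Proof of Theorem 2

### 6.1 A coloring problem

An instance of our intermediate problem has colors 1,…,q, resources 1,…,q, and a set of *items*. Each item has a nonempty set of resources and a list of three colors (a₁,a₂,a₃), where a₁ > a₃ are odd and a₂ is even. The task is to color each item from its list so that items sharing a resource receive different colors.

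This is a form of list edge coloring of hypergraphs. The next lemma is in the spirit of the lower bound for list edge coloring in [KS18].

**Lemma 10.** Let Φ be a CNF formula with N variables, in which each clause has two or three distinct variables and each variable occurs in one to three clauses. In polynomial time, Φ can be converted to an equivalent instance with O(N) items and $q=O(\sqrt N)$.

*Proof.* Each variable shares a clause with at most six others. Color the variables greedily and split the color classes. This gives $O(\sqrt N)$ groups of size at most $\lceil\sqrt N\rceil$, such that the variables of each clause lie in different groups.

A clause shares a group with $O(\sqrt N)$ other clauses. So we can greedily give each clause one of $O(\sqrt N)$ resources, such that clauses with the same resource share no group.

Give each group g its own odd colors $T_g,F_g$ and even colors $\mu_g,\nu_g$. For a variable x in g, put $\gamma(x)=F_g$ and $\gamma(\neg x)=T_g$. Create the following items.

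- For each variable x in a group g, create two items with colors $\{T_g,F_g,\mu_g\}$. Both use the resources of all clauses containing x.
- For each clause l₁ ∨ l₂ ∨ l₃, create two items using its resource. Their colors are $\{\gamma(l_1),\gamma(l_2),\nu_g\}$ and $\{\gamma(l_2),\gamma(l_3),\nu_g\}$, where g is the group of l₁. For a two-literal clause, take l₃ = l₁.

In a valid coloring, at least one item of x avoids $\mu_g$. Choose one, and set x true if its color is $T_g$ and false otherwise. Some item of each clause has a color γ(l). The items of the variable of l cannot have this color, so l is true.

Conversely, take a satisfying assignment. Color the two items of each variable with its truth value and with $\mu_g$. Color the two items of each clause with γ(l), for a true literal l, and with $\nu_g$. The items of a clause and of its variables receive distinct colors, all belonging to the groups of that clause. Other clauses with the same resource involve other groups. ∎

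### 6.2 The graph

Given an instance, put

$$h=100q,\qquad\theta=2h+1,\qquad\ell=20q.$$

We first describe a placement of vertices in a tree rooted at a node y. It depends on a choice s ∈ {1,2,3} for each item, which selects the color $a_s$. We then define a graph G that does not depend on these choices.

The *depth* δ(v) is the distance from y. A *branch* is a component of the tree minus y. Vertices not in a common branch are at distance δ(u) + δ(v). The vertices are divided into *blocks* of three kinds.

**Rulers.** There are two rulers. For the first, take a path of length ℓ from y, and attach a path $p_{-2\theta},\dots,p_{2\theta}$ with p₀ at its far end. The vertices of the block are the pᵢ, so δ(pᵢ) = ℓ + |i|. The second ruler, with vertices p′ᵢ, is a copy in another branch.

**Anchors and fences.** For each color a there is an *anchor* at depth 10a. There is also a *fence*, at depth 10a + 1 if a is odd and 10a + 2 if a is even. Each of these vertices is a block by itself and lies on its own path from y.

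**Items.** For an item with list (a₁,a₂,a₃), put Dᵢ = θ − 10aᵢ. Take three paths P₁, P₂, P₃ that start together at y. The path P₁ leaves the other two at depth

$$t_1=h-5(a_1+a_2),$$

and P₂ and P₃ separate at the greater depth

$$t_2=h-5(a_2+a_3)+[s\ne1].$$

Here [·] is 1 if the condition holds and 0 otherwise. Place seven *deep* vertices as follows.

| Path | Vertices and their depths |
|---|---|
| P₁ | u₁ at D₁ + [s=1]; g₂ at D₂ − 1 |
| P₂ | g₁ at D₁; f at D₂ − [s=1]; u₃ at D₃ + 2[s=3] |
| P₃ | u₂ at D₂ + 2[s=2]; g₃ at D₃ |

The *index* of uᵢ and gᵢ is i, and that of f is 2. For each resource j of the item, also place two *ports* on P₁, at depths h + 1 − 10j and h + 1 + 10j.

Finally, identify the first edge of the item with the first edge of the path to the anchor of $a_s$. Apart from these identifications, the trees of different blocks share only y.

Deep vertices have depths in [190q, θ]. Ports have depths in [90q+1, 110q+1]. Both t₁ and t₂ lie in [90q, 100q].

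**Lemma 11.** Within an item, the pairs at distance at most θ do not depend on s. They include all pairs containing a port, and all consecutive pairs in the sequences

$$u_1,g_2,g_1,f\qquad\text{and}\qquad u_2,g_3,f,u_3.$$

They include neither u₁f nor u₂u₃.

*Proof.* Vertices on the same path are within θ of each other. A port is within (20q+1) + (θ−90q) ≤ θ of every deep vertex on another path.

For deep vertices u on P₁ and v on P₂ or P₃,

$$d(u,v)=\theta+1+\delta(u)+\delta(v)-D_1-D_2.$$

For deep vertices u on P₂ and v on P₃,

$$d(u,v)=\theta+1+\delta(u)+\delta(v)-D_2-D_3-2[s\ne1].$$

The terms Dᵢ cancel for exactly five pairs. For every s, these satisfy

$$d(g_1,g_2)=\theta,\quad d(f,g_3)\le\theta,\quad d(u_1,f)=d(u_2,u_3)=\theta+1,\quad d(u_1,u_2)>\theta.$$

Every other distance has the form θ + Dᵢ − Dⱼ + ε, where i ≠ j are independent of s and |ε| ≤ 5. Since |Dᵢ − Dⱼ| ≥ 10, its comparison with θ does not depend on s. ∎

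Define the *nominal depth* of a deep vertex of index i to be Dᵢ. The nominal depth of any other vertex is its depth above.

We can now define G. Two vertices in the same block are adjacent if their distance above is at most θ. Two vertices in different blocks are adjacent if their nominal depths sum to at most θ.

### 6.3 A valid coloring gives a model

Choose each s according to the coloring. Only pairs in different blocks need checking. Their distance is the sum of their depths, minus 2 if they share a branch.

- **A ruler vertex and any other vertex.** They do not share a branch. Unless the other vertex is deep, both depths are nominal. If it is deep, the actual and nominal sums are both at least 210q > θ.
- **An anchor or fence, and an anchor, fence or port.** The sum of the depths is less than θ, and the pair is an edge.
- **A deep vertex, and a deep vertex or port.** The distance and the nominal sum both exceed θ.
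- **Two ports.** Their depths sum to θ + 1 plus a multiple of 10. Sharing a branch matters only if that multiple is zero. In that case their items share a resource, so they have different colors and lie in different branches.
- **A deep vertex of index i, and the anchor or fence of a color a ≠ aᵢ.** The distance and the nominal sum are both within 4 of θ + 10(a − aᵢ). So they lie on the same side of θ.
- **A deep vertex of index i, and the fence of aᵢ.** This is a non-edge. The vertices lie in different branches, and their depths sum to at least θ + 1.
- **A deep vertex of index i, and the anchor of aᵢ.** This is an edge. The sum of the depths exceeds θ only for $u_s$, and then by at most 2. That vertex shares a branch with the anchor.

Thus the placement is a model of G.

### 6.4 A model gives a valid coloring

Now fix an arbitrary model of G.

**Step 1: the middle of each ruler is a path.** Powers of paths play a similar role in [WB09].

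Consider a chain of intervals in $p_{-\theta},\dots,p_\theta$ with sizes 1, 2, …, θ + 1. When an interval ending at $p_b$ is extended by $p_{b+1}$, the vertex $p_{b-\theta}$ is within θ of all old members but not of the new one. Extensions to the left are symmetric.

By (1) and (2), the diameter therefore strictly increases at each step. The diameters are integers between 0 and θ, so each equals the size of its interval minus one.

Every interval of size two or three belongs to such a chain. So consecutive vertices are at distance 1, and vertices two apart are at distance 2. Hence $p_{-\theta},\dots,p_\theta$ is a path in the tree. The same holds for the second ruler.

**Step 2: anchors, fences and ports have their nominal depths.** Let v lie outside the first ruler and have nominal depth δ₀ ≤ θ − ℓ. Put j = θ − ℓ − δ₀, so 0 ≤ j < θ.

The vertex v is adjacent to $p_{-j}$ and $p_j$, so (1) gives d(v,p₀) + j ≤ θ. It is not adjacent to $p_{j+1}$, so d(v,p₀) + j + 1 > θ. Hence d(v,p₀) = ℓ + δ₀. The same holds for the second ruler.

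In particular, d(p₀,p′₀) = 2ℓ. Let y be the middle node of this path, and measure depths δ from y. Applying (1) to {p₀,p′₀} shows that every anchor, fence and port has its nominal depth.

**Step 3: each item lies in one branch.** The non-edges to the fences give

$$\delta(u_1),\delta(g_1)\ge D_1,\qquad\delta(u_2),\delta(g_2),\delta(f)\ge D_2-1,\qquad\delta(u_3),\delta(g_3)\ge D_3.$$

Adjacent vertices whose depths sum to more than θ must share a branch. This applies to every port and every deep vertex of the same item.

**Step 4: each item shares a branch with an anchor from its list.** We claim that if a, b, c, e is a path of G and ae is a non-edge, then

$$\delta(a)>\delta(c)\quad\text{or}\quad\delta(e)>\delta(b).\tag{9}$$

Suppose not. Then each of the three edges has depth sum at least δ(a) + δ(e). So the ends of each edge have their lowest common ancestor at depth at least (δ(a) + δ(e) − θ)/2. The same then holds for a and e. This gives d(a,e) ≤ θ, a contradiction.

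Apply (9) to the two sequences of Lemma 11. If δ(u₁) ≤ D₁, the first gives δ(f) > δ(g₂), and so δ(f) ≥ D₂. The second then gives δ(u₂) > D₂ or δ(u₃) > D₃.

Thus $\delta(u_s)>D_s$ for some s. The vertex $u_s$ is adjacent to the anchor of $a_s$, and their depths sum to more than θ. So they share a branch. Give the item the color $a_s$.

**Step 5: the coloring is valid.** Suppose two items of the same color share a resource j. Take the port of depth h + 1 − 10j from one and the port of depth h + 1 + 10j from the other. Their depths sum to θ + 1, so they are non-adjacent. But they lie in the same branch, so their distance is at most θ − 1. This is a contradiction.

### 6.5 Conclusion of the proof

By the sparsification lemma [IPZ01] and the standard occurrence reduction [T84], ETH implies that the formulas of Lemma 10 cannot be decided in time $2^{o(N)}$.

From such a formula we have constructed, in polynomial time, a graph that is a k-leaf power exactly when the formula is satisfiable, where $k=\theta+2=O(\sqrt N)$. An algorithm with running time $2^{o(k^2)}n^{O(1)}$ would therefore contradict ETH. ∎

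## 7. Concluding remarks

A *k-Steiner power* is an induced subgraph of the k-th power of a tree. Equivalently, it has an injective model with θ = k. Theorem 1 holds for these graphs after two changes. First, define tautness among injective models; unfolding preserves injectivity because it never decreases a distance. Second, add the requirement $i+d_Q(x,y)+j>0$ to test (3).

Theorem 1(a) is optimal in k under ETH, and Theorem 1(b) is optimal in the input size. We leave open whether a single algorithm achieves $2^{O(k^2)}(n+m)$.
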